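\documentclass{amsart}

\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}[thm]{Remark}

\def\dto{\dashrightarrow}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\PP{{\bf P}}
\def\AA{{\bf A}}
\def\CC{{\mathbb C}}
\def\KK{{\mathbb K}}
\def\ff{{\bf f}}
\def\gg{{\bf g}}
\def\uu{{\bf u}}
\def\vv{{\bf v}}
\def\ww{{\bf w}}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Jc}{\mathcal J}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Qc}{\mathcal Q}
\newcommand{\Uc}{\mathcal U}
\newcommand{\Xc}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
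\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hess}{Hess}

\title{The dimension of the space of birational maps of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study how many parameters a birational map of given degree can depend on. First, we prove that after fixing a negligible number of parameters, any large family of birational maps from a product of projective spaces to $\PP^n$ varies only by M\"obius transformations on the fibers of a fixed fibration by rational curves. Then, for every $n\geq 3$ and all large $d$, we compute the exact dimension of the variety of Cremona maps of $\PP^n$ of degree $d$, and we show that the de Jonqui\`eres maps form its only component of maximal dimension. Finally, we obtain the asymptotic dimension of the varieties of polynomial automorphisms and of the birational tensor-product maps used in geometric modeling.
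\end{abstract}

\section{Introduction}

Among the $(n+1)$-tuples of complex forms of degree $d$ in $n+1$ variables, without common factor and taken up to a scalar, those that define a birational map $\PP^n\dto\PP^n$ form a quasi-projective variety $\Bir_d(\PP^n)$ \cite{BF}. Whether a given tuple belongs to it can be decided from the equations of a Rees algebra \cite{DHS}, and such criteria have been extended to bigraded maps by Botbol, Bus\'e, Chardin, Hassanzadeh, Simis and Tran \cite{BBC} and to multigraded maps in \cite{BCD}. Much less is known about the variety itself. In the plane, it has dimension $4d+6$ for $d\geq 2$, and its largest component consists of de Jonqui\`eres maps \cite{Ng,BCM}; the number of components is studied in \cite{CCMMM}. For $n\geq 3$, components have been described in low degree: for quadratic and cubic maps of $\PP^3$ \cite{PRV,DH}, quadratic maps of $\PP^4$ \cite{GM} and trilinear maps \cite{BGS}. In arbitrary degree, Pan \cite{Pan} computed the dimension of the set of stellar maps, which send the lines through a point to the lines through a point. This gives a lower bound. To our knowledge, the dimension of $\Bir_d(\PP^n)$ has not been determined for any $n\geq 3$ and $d$ large, even asymptotically.

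\medskip

Our main result (Theorem \ref{thm:main}) settles this question. For every $n\geq 3$ and every sufficiently large $d$,
$$
\dim \Bir_d(\PP^n)=\binom{d+n-1}{n-1}+2\binom{d+n-2}{n-1}+\binom{d+n-3}{n-1}+n^2+2n-2,
$$
and the de Jonqui\`eres maps are dense in the only component of this dimension. For instance, $\dim\Bir_d(\PP^3)=2d^2+2d+14$ for large $d$. The statement fails in small degree, and we do not compute the threshold. The multigraded form of the question is raised by geometric modeling, where one wants to keep a parameterization birational while its coefficients are modified \cite{BBC,SGW,BM}. The dimension of the space of birational maps measures the freedom that is left to the designer.

\medskip

Section \ref{sec:general} deals with maps from a product of projective spaces to $\PP^n$. After an explicit bound that holds in every multidegree, we prove a structure theorem (Theorem \ref{thm:structure}): a family of maps of degree $d$ with more than $\kappa d^{n-1-\varepsilon}$ parameters has a subfamily, of codimension at most $\kappa d^{n-1-\varepsilon}$, whose members all send one fixed fibration by rational curves to another in the same way. The Noether equalities, on which the planar proof rests, are not available here. Instead, we fix the deepest part of the base locus by means of a multiplier ideal of low degree, in the manner of Demailly's approximation \cite{DEL}, and we study the slopes of the tangent sheaf on a resolution of this ideal. The fibration is then produced by the theorem of Bogomolov--McQuillan and Campana--P\u{a}un on positive foliations \cite{BMc,CP}.

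In Section \ref{sec:cremona}, we count the parameters of such fibered families and deduce the main theorem. We also show that the polynomial automorphisms of $\AA^n$ of degree at most $d$ depend asymptotically on the same number of parameters as the elementary ones.

Section \ref{sec:modeling} returns to modeling. We show that birational tensor-product maps have no more parameters than the boundary of their control net, so that the tuning of weights proposed in \cite{BBC} cannot work for a general net of high degree. We also prove that those of multidegree $(d,\ldots,d)$ have asymptotically $4d^{n-1}$ parameters.

\section{General structure of large families}\label{sec:general}

In this section, $V$ is a product of complex projective spaces and $n=\dim V\geq 2$. Every ample divisor $A$ on $V$ is very ample, and $T_V$, $-K_V$ and $(n+1)A+K_V$ are globally generated. Divisors are identified with their pull-backs to birational models.

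For an ample divisor $L$, let $\Bc(V,L)\subset H^0(V,L)^{n+1}$ be the constructible set of tuples $\ff=(f_0,\ldots,f_n)$ without common factor that define a birational map $\phi:V\dto\PP^n$. We set $\Bir(V,L)=\Bc(V,L)/\CC^*$. A \emph{family} is an irreducible locally closed subvariety $W$ of $H^0(V,L)^{n+1}$ contained in $\Bc(V,L)$. Its tangent vectors are viewed as tuples $\dot\ff\in H^0(V,L)^{n+1}$.

Given $\ff\in\Bc(V,L)$, we denote by $I\subset\Oc_V$ its base ideal, by $X\to V$ a log resolution of $I$ and by $q:X\to\PP^n$ the induced morphism. We write $I\Oc_X=\Oc_X(-G)$ and $B=L-G$, so that $\Oc_X(B)=q^*\Oc(1)$. The divisor $G$ is exceptional over $V$.

\subsection{Tangent vectors and multiplier ideals}

Recall that the multiplier ideal $\Jc(I^c)$ is the direct image of $\Oc_X(K_{X/V}-\lfloor cG\rfloor)$. We write $k_E$ for the coefficient of a prime divisor $E$ in the relative canonical divisor. We will use the following facts from \cite[9.5.35, 9.5.20, 9.4.26, 9.5.13]{Laz}.
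\begin{itemize}
\item[(a)] If $W$ is smooth and $\Ic$ is a nonzero ideal on $W\times V$, then for general $t\in W$ the restriction of $\Jc(\Ic^c)$ to $\{t\}\times V$ is the multiplier ideal of the restriction of $\Ic$.
\item[(b)] $I\subset\Jc(I)\subset\Jc(I^{1/m})^m$ for every integer $m\geq1$.
\item[(c)] If $A$ is very ample, $I(dA)$ is globally generated and $j>cd$ is an integer, then $\Jc(I^c)(K_V+(j+n)A)$ is globally generated.
\item[(d)] $\ord_E(g)\leq (k_E+1)\mult_x(g)$ for every point $x$ of the center of $E$ and every function $g$ regular at $x$.
\end{itemize}

The next lemma is a version for families of the inclusion of Jacobian ideals in multiplier ideals \cite{ELSV}.

\begin{lem}\label{lem:adjoint}
Let $\ff$ be a general member of a family $W\subset \Bc(V,L)$. The components of every $\dot\ff\in T_\ff W$ belong to $H^0(V,\Jc(I)(L))=H^0(X,B+K_{X/V})$.
\end{lem}

\begin{proof}
We may assume that $W$ is smooth. Let $\Ic$ be the ideal generated on $W\times V$ by the components of the universal tuple. The components of $\dot \ff$ are restrictions of derivatives of these generators. By (a), it is enough to prove that
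$$\ord_E(\partial g/\partial z_1)+k_E\geq\ord_E(g)$$
for every local function $g$, every system of local coordinates $z_1,\ldots,z_s$ on $W\times V$ and every prime divisor $E$ over $W\times V$ with $\ord_E(\Ic)>0$.

The center of such a divisor has dimension at most $s-2$. Hence $\omega=dz_2\wedge\cdots\wedge dz_s$ restricts to zero on $E$. If $y$ is a local equation of $E$, this means that $dy\wedge\omega$ vanishes along $E$. Writing $g=y^eu$ with $e=\ord_E(g)$, we get that
$$
\frac{\partial g}{\partial z_1}\,dz_1\wedge\cdots\wedge dz_s=dg\wedge\omega=ey^{e-1}u\,dy\wedge\omega+y^e\,du\wedge\omega
$$
vanishes to order at least $e$ along $E$.
\end{proof}

\begin{thm}\label{thm:boundary}
For every ample divisor $L$ on $V$, we have
$$\dim\Bir(V,L)\leq (n+1)\left(h^0(V,L)-h^0(V,L+K_V)\right)-1.$$
\end{thm}

\begin{proof}
Since $q$ is birational,
$$H^0(V,\Jc(I)(L+K_V))=H^0(X,K_X+B)=H^0(\PP^n,\Oc(-n))=0.$$
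A general section $s$ of $-K_V$ is a nonzerodivisor modulo $\Jc(I)$. Therefore the subspaces $s\cdot H^0(V,L+K_V)$ and $H^0(V,\Jc(I)(L))$ of $H^0(V,L)$ meet trivially. We conclude by Lemma \ref{lem:adjoint}.
\end{proof}

For sharper results we need the directions of the tangent vectors. Let $\dot\phi$ be the variation of $\phi$ determined by $\dot\ff$, and consider the rational vector field $\xi=(d\phi)^{-1}(\dot\phi)$ on $V$. As $\ff$ has no common factor, $\xi=0$ if and only if $\dot\ff\in\CC\ff$.

Let $Y\to V$ be a birational morphism with $Y$ smooth and projective, and suppose that $X\to V$ factors through $p:X\to Y$. Both $p^*T_Y$ and $q^*T_{\PP^n}$ are sheaves of rational vector fields on $X$ that contain $T_X$. We set
$$\Nc=p^*T_Y+q^*T_{\PP^n}.$$

\begin{lem}\label{lem:N}
Fix $Y$ and a family $W$. For general $\ff\in W$, one can choose $X$ dominating $Y$ so that $\xi\in H^0(X,\Nc)$ for all $\dot\ff\in T_\ff W$. The numerical class $p_*(B^{n-1})$ on $Y$ does not depend on the general member $\ff$.
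\end{lem}

\begin{proof}
Take a log resolution $\Xc\to W\times V$ of the universal base ideal that dominates $W\times Y$. After shrinking $W$, the morphism $\Xc\to W$ is smooth and its fibers are log resolutions of the base ideals. Intersection numbers are constant in this family, which proves the last assertion.

Let $X$ be the fiber over $\ff$. Near any point of $X$, lift $\dot\ff$ to a section of $T_\Xc|_X$. Let $\xi_1$ and $\xi_2$ be its images in $p^*T_Y$ and $q^*T_{\PP^n}$. The chain rule gives $\xi=\xi_2-\xi_1$.
\end{proof}

\subsection{Estimates for linear systems}

From now on, $A$ is a fixed ample divisor on $V$ and $L=dA$. \emph{The constants implied by $O(\cdot)$ depend only on $V$ and $A$.} In particular, they do not depend on the models $X$ and $Y$.

For nef $\mathbb Q$-divisors $D,D'$ on a projective variety of dimension $n$, recall the inequalities of Khovanskii--Teissier and of Siu \cite[\S1.6.A and 2.2.15]{Laz}:
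\begin{itemize}
\item[(e)] $(D^{n-1}\cdot D')\,(D'^n)^{n-2}\leq (D\cdot D'^{n-1})^{n-1}$;
\item[(f)] if $D^n>n\,D^{n-1}\cdot D'$, then $D-D'$ is big.
\end{itemize}

We will test divisors against two curves on $X$. The first, $\ell=B^{n-1}$, is the preimage of a general line of $\PP^n$, and $q$ is an isomorphism near it. The second, $\lambda=A^{n-1}$, is the preimage of a general complete intersection curve of $V$, and $X\to V$ is an isomorphism near it. We use the same letters for their images in $Y$. Setting $\beta=A\cdot\ell$, we have
\begin{equation}\label{eq:numbers}
B\cdot\ell=1,\quad B\cdot\lambda=dA^n,\quad \beta^{n-1}\geq d,\quad K_{X/V}\cdot\ell\leq(n+1)(\beta-1).
\end{equation}
The third relation follows from (e), and the fourth from $K_X\cdot\ell=-n-1$ and the nefness of $(n+1)A+K_V$. Moreover, every torsion-free quotient $\Gc$ of $T_Y$ satisfies
\begin{equation}\label{eq:nonneg}
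c_1(\Gc)\cdot\ell\geq0,\qquad c_1(\Gc)\cdot\lambda\geq 0.
\end{equation}
Indeed, there is a nonzero map from an exterior power of $T_X$ to $p^*\det\Gc$, and $T_X$ is globally generated on $\ell$ and on $\lambda$.

\begin{lem}\label{lem:thin}
Let $D$ be an effective divisor on $X$, and let $M$ be the moving part of $|D|$ on a higher model where it is base point free. Then
$$h^0(X,D)\leq n\,\frac{D\cdot\ell+1}{\beta}\,\left((M+B)^{n-1}\cdot A\right)+n,$$
and $(M+B)^{n-1}\cdot A\leq(D\cdot\lambda+dA^n)^{n-1}$.
\end{lem}

\begin{proof}
The system $|M+B|$ defines a generically finite morphism onto a non-degenerate variety. The degree of such a variety exceeds its codimension, so
$$h^0(D)\leq h^0(M+B)\leq (M+B)^n+n.$$
Set $\theta=(D\cdot\ell+1)/\beta$. Then $(M+B-\theta A)\cdot\ell\leq 0$, hence $M+B-\theta A$ is not big. By (f), $(M+B)^n\leq n\theta\,(M+B)^{n-1}\cdot A$. The last assertion follows from (e).
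\end{proof}

\begin{lem}\label{lem:normal}
Let $\Fc\subset T_Y$ be either zero or a saturated subsheaf of rank one. Assume that $c_1(T_Y/\Fc)\cdot\ell\leq\theta\beta$ and $c_1(T_Y/\Fc)\cdot\lambda\leq nd$. Then the sections of $\Nc$ that are generically tangent to $\Fc$ form a subspace of $H^0(X,\Nc)$ of codimension
$$O\left(1+(\theta+\beta^{-1})\,d^{n-1}\right).$$
\end{lem}

\begin{proof}
Let $\Qc$ be the quotient of $\Nc$ by the saturated subsheaf that agrees generically with $p^*\Fc$. Let $r$ be its rank and $\Oc_X(D)=\det\Qc$. The sheaf $\Qc$ is generically generated by global sections, because $q^*T_{\PP^n}$ is. Choose $r$ sections that form a basis at the generic point. Taking wedge products with $r-1$ of them at a time embeds $H^0(\Qc)$ into $H^0(D)^r$. It remains to bound $h^0(D)$.

Note that $\Fc$ is zero or invertible. Near $\ell$ we have $\Nc=p^*T_Y$, and near $\lambda$ we have $\Nc=q^*T_{\PP^n}$. In both cases $\Nc$ contains $p^*\Fc$, and saturating can only increase the degree of this subsheaf. Therefore
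\begin{align*}
D\cdot\ell&\leq c_1(T_Y/\Fc)\cdot\ell\leq\theta\beta,\\
D\cdot\lambda&\leq\left((n+1)B+K_Y+c_1(T_Y/\Fc)\right)\cdot\lambda\leq (n+1)dA^n+nd.
\end{align*}
We conclude by Lemma \ref{lem:thin}.
\end{proof}

Let now $\alpha$ be a nonzero movable curve class on $Y$. The slope of a torsion-free sheaf $\Gc$ is $c_1(\Gc)\cdot\alpha/\operatorname{rank}\Gc$. We need two more results.
\begin{itemize}
\item[(g)] Harder--Narasimhan filtrations with respect to $\alpha$ exist and are unique, and the maximal slope is additive under reflexive tensor products \cite[\S2 and Theorem 4.2]{GKP}.
\item[(h)] If $\Fc\subset T_Y$ is saturated of rank one and $c_1(\Fc)\cdot\alpha>0$, then $\Fc$ is generically the relative tangent sheaf of a dominant rational map $Y\dto Z$ whose general fibers are irreducible rational curves \cite[Theorem 1.1]{CP} (see also \cite{BMc}).
\end{itemize}
We denote by $\mu_1\geq\cdots\geq\mu_n$ the Harder--Narasimhan slopes of $T_Y$, repeated according to the ranks. The following Wronskian-type estimate says that two positive slopes force a divisor to have small volume.

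\begin{lem}\label{lem:wronskian}
Assume that $\mu_2>0$ and $\mu_n\geq 0$. Let $\Sigma$ be a nef divisor on $Y$ such that $RA-\Sigma$ is effective for an integer $R\geq1$. Then
$$\Sigma^n=O\left((\Sigma\cdot\alpha)^2\,\mu_2^{-2}\,R^{n-2}\right).$$
\end{lem}

\begin{proof}
Let $\Ec\subset T_Y$ be the smallest term of the Harder--Narasimhan filtration that has rank at least two, and let $\Gc=T_Y/\Ec$. The minimal slope of $\Ec$ is $\mu_2$. We work outside a subset of codimension two, where $\Ec$ is a subbundle. There, $\Sym^j\Omega_Y$ has a filtration with quotients
$$\mathcal S_{i,j}=\Sym^i\Ec^*\otimes\Sym^{j-i}\Gc^*,\qquad 0\leq i\leq j.$$
By (g) and the assumption $\mu_n\geq 0$, the maximal slope of $\mathcal S_{i,j}$ is at most $-i\mu_2$.

Fix $k\geq1$ and set $U=H^0(Y,k\Sigma)$. Let $\Uc_j\subset U\otimes\Oc_Y$ be the kernel of the evaluation of jets of order less than $j$. Then $\Uc_j/\Uc_{j+1}$ embeds in $\Sym^j\Omega_Y(k\Sigma)$. A nonzero section of $kRA$ has multiplicity at most $kRA^n$ at every point of $V$, so $\Uc_j=0$ for $j>kRA^n$. Refining, we obtain a filtration of $U\otimes\Oc_Y$ whose quotients are subsheaves of the $\mathcal S_{i,j}(k\Sigma)$ with $j\leq kRA^n$. Let $u_{i,j}$ be their ranks. Since $U\otimes\Oc_Y$ has degree zero,
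$$0\leq\sum_{i,j}u_{i,j}\,(k\,\Sigma\cdot\alpha-i\mu_2).$$
Hence at least half of $\dim U=\sum u_{i,j}$ comes from indices $i\leq i_0:=2k\,\Sigma\cdot\alpha/\mu_2$.

The sum of the ranks of the corresponding $\mathcal S_{i,j}$ counts monomials in $n$ variables, of degree at most $kRA^n$, in which two specified variables have exponent at most $i_0$. Thus
$$h^0(Y,k\Sigma)\leq 2\,(i_0+1)^2\,(kRA^n+1)^{n-2}.$$
Dividing by $k^n/n!$ and letting $k$ tend to infinity gives the result.
\end{proof}

\subsection{Large families and fibrations}

We say that a family $W$ is \emph{fibered} if there are dominant rational maps $\pi:V\dto Z$ and $\pi':\PP^n\dto Z$, whose general fibers are irreducible rational curves, such that $\pi'\circ\phi=\pi$ for every member $\phi$ of $W$. Any two members then differ by a M\"obius transformation on each general fiber of $\pi$. Set $\varepsilon=1/(n+13)$.

\begin{thm}\label{thm:structure}
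There is a constant $\kappa=\kappa(V,A)$ with the following property. For every $d\geq1$, every family $W\subset\Bc(V,dA)$ with $\dim W>\kappa d^{n-1-\varepsilon}$ contains a fibered family of dimension at least $\dim W-\kappa d^{n-1-\varepsilon}$.
\end{thm}

\begin{proof}
Set
$$m=\lceil d^{4/5}\rceil,\qquad N=\lceil d/m\rceil,\qquad R=N+n+2,\qquad\tau=N^{-1/3}.$$
Then $\frac12d^{1/5}\leq N\leq 2d^{1/5}$ and $d\leq mN\leq 4d$. In view of \eqref{eq:numbers}, the three quantities $N^{2n}$, $\tau d^{n-1}$ and $\beta^{-1}d^{n-1}$ are $O(d^{n-1-\varepsilon})$.

\smallskip

We begin by fixing a multiplier ideal. To $\ff\in W$ we attach $\fa=\Jc(I^{1/m})$. By (c) and the global generation of $-K_V$, the sheaf $\fa((R-1)A)$ is globally generated. So $\fa$ is determined by the subspace $H^0(\fa(RA))$ of $H^0(V,RA)$, and the latter has dimension $O(N^n)$. By (a) and generic base change, these subspaces define a morphism from a dense open subset of $W$ to a Grassmannian of dimension $O(N^{2n})$. Taking a component of a fiber, we get a family $W'\subset W$ on which $\fa$ is constant, with
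\begin{equation}\label{eq:Wprime}
\dim W'\geq\dim W-O(d^{n-1-\varepsilon}).
\end{equation}

Fix a log resolution $Y\to V$ of $\fa$. Write $\fa\Oc_Y=\Oc_Y(-F)$ and $\Sigma=RA-F$, so that $\Sigma-A$ is nef. Let $\ff$ be general in $W'$ and let $X$ be given by Lemma \ref{lem:N}. The movable class
$$\alpha=\frac{\ell}{\beta}+\frac{\lambda}{d}$$
on $Y$ does not depend on $\ff$. Neither does the Harder--Narasimhan filtration of $T_Y$ with respect to it. By \eqref{eq:nonneg}, we have $\mu_n\geq0$.

\smallskip

{\sc Claim:} $\Sigma\cdot\alpha=O(1)$.

Each component of $G$ is exceptional, so it appears in $K_{X/V}$ with coefficient at least one. By the definition of $\fa$, we thus have on $X$
$$F\geq\lfloor G/m\rfloor-K_{X/V}\geq G/m-2K_{X/V}.$$
Since $G=dA-B$, the relations \eqref{eq:numbers} give
$$\Sigma\cdot\ell\leq\left(R-\frac dm\right)\beta+\frac1m+2(n+1)\beta\leq(3n+6)\beta.$$
As $\Sigma\cdot\lambda\leq RA^n=O(d)$, the claim is proved. We now distinguish three cases.

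\smallskip

\textbf{\underline{Case 1:}} $\mu_2>\tau$. Lemma \ref{lem:wronskian} and the claim give $\Sigma^n=O(\tau^{-2}N^{n-2})$. We apply Lemma \ref{lem:thin} to $D=B+K_{X/V}$, which satisfies $D\cdot\ell+1\leq(n+1)\beta$. By (b), the $f_i$ and all the elements of $H^0(X,D)=H^0(V,\Jc(I)(dA))$ are sections of $\fa^m(dA)$. As $mR\geq d$, the classes $m\Sigma-B$ and $m\Sigma-M$ are effective. Since $A$, $B$, $M$, $\Sigma$ and $\Sigma-A$ are nef, we deduce that
$$(M+B)^{n-1}\cdot A\leq(2m)^{n-1}\,\Sigma^{n-1}\cdot A\leq(2m)^{n-1}\,\Sigma^n.$$
The right-hand side is $O(d^{n-1}\tau^{-2}N^{-1})=O(\tau d^{n-1})$. By Lemma \ref{lem:adjoint},
$$\dim W'\leq(n+1)\,h^0(X,D)=O(d^{n-1-\varepsilon}).$$

\smallskip

In the two other cases $\mu_2\leq\tau$. We set $\Fc=0$ if $\mu_1\leq\tau$. Otherwise we let $\Fc$ be the first term of the Harder--Narasimhan filtration, which has rank one. Either way, $c_1(T_Y/\Fc)\cdot\alpha\leq n\tau$. By \eqref{eq:nonneg}, this implies
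$$c_1(T_Y/\Fc)\cdot\ell\leq n\tau\beta,\qquad c_1(T_Y/\Fc)\cdot\lambda\leq nd.$$
Lemmas \ref{lem:N} and \ref{lem:normal} show that the subspace
$$T_0=\{\dot\ff\in T_\ff W' \mid \xi\text{ is tangent to }\Fc\}$$
has codimension $O(d^{n-1-\varepsilon})$ in $T_\ff W'$.

\smallskip

\textbf{\underline{Case 2:}} $\mu_1\leq\tau$. Then $T_0\subset\CC\ff$, and again $\dim W'=O(d^{n-1-\varepsilon})$. By \eqref{eq:Wprime}, Cases 1 and 2 are excluded if $\kappa$ is large enough.

\smallskip

\textbf{\underline{Case 3:}} $\mu_2\leq\tau<\mu_1$. By (h), $\Fc$ is tangent to a fibration $\pi:V\dto Z$ by rational curves, which does not depend on $\ff$. Embed $Z$ in a projective space. On a dense open subset of $W'$, the maps $\pi\circ\phi^{-1}:\PP^n\dto Z$ are given by tuples of forms of constant degree without common factor. This defines a morphism $\Theta$ from that open subset to a projective space of tuples.

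The variation of $\pi\circ\phi^{-1}$ in the direction $\dot\ff$ is $-d\pi(\xi)\circ\phi^{-1}$, which is zero for $\dot\ff\in T_0$. As the tuples have no common factor, $d\Theta$ vanishes on $T_0$. So the image of $\Theta$ has dimension $O(d^{n-1-\varepsilon})$. A component of a fiber of $\Theta$ is a fibered family, and by \eqref{eq:Wprime} it has the required dimension.
\end{proof}

\section{Cremona maps of large degree}\label{sec:cremona}

In this section, we bound the dimension of fibered families and determine which of them come close to the bound. We set
$$\nu(k)=\binom{k+n-1}{n-1}\ \text{ for } k\geq0,\qquad \nu(k)=0\ \text{ for } k<0.$$
This is the dimension of the space of forms of degree $k$ on $\PP^{n-1}$. When $V=\PP^n$, we take for $A$ a hyperplane and we write $\Bc_d=\Bc(\PP^n,dA)$.

\subsection{Counting parameters in a fibered family}

Let $W\subset\Bc(V,L)$ be a fibered family. Choose a smooth projective model $\tilde V\to V$ on which $\pi$ is a morphism, and let $C\simeq\PP^1$ be a general fiber. After shrinking $W$, the divisorial fixed part $\tilde G$ of the pull-back of $\ff$ to $\tilde V$ is the same for all $\ff\in W$, because it is supported on the finitely many exceptional divisors. The members of $W$ and their tangent vectors are then tuples of sections of $L-\tilde G$. As such, a member has a zero locus of codimension at least two, which misses the general fiber. The integer $b=(L-\tilde G)\cdot C$ is therefore the degree of the curve $\phi(C)$, which is a fiber of $\pi'$.

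Choose a factor of $V$ on which $C$ has nonconstant projection. Let $H\subset V$ be the preimage of a general hyperplane of this factor, and let $\rho_H:W\to H^0(H,L)^{n+1}$ be the restriction map.

\begin{lem}\label{lem:restrict}
Let $H,H'$ be general choices as above. Then:
\begin{itemize}
\item[(i)] $\dim W\leq\dim\rho_H(W)+\dim\rho_{H'}(W)$, and $\dim W\leq\dim\rho_H(W)$ if $H\cdot C\geq 2$;
\item[(ii)] if $\rho_H(W)\subset S^{n+1}$ for a subspace $S\subset H^0(H,L)$, then $\dim\rho_H(W)\leq2\dim S$.
\end{itemize}
In particular, $\dim W\leq 4h^0(H,L)$.
\end{lem}

\begin{proof}
(i) Take $\ff$ and $C$ general. For all $\gg\in W$ near $\ff$, the restriction $\gg|_C$ is a tuple of binary forms of degree $b$, without common zero, that parameterizes birationally the same curve $\phi(C)$. So $\gg|_C$ lies in the ${\rm GL}_2$-orbit of $\ff|_C$. Hence, for every $\dot\ff\in T_\ff W$, there is a $2\times2$ matrix $\gamma$ such that
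$$\dot\ff|_C(z)=d(\ff|_C)_z(\gamma z)\qquad\text{for all } z\in\CC^2.$$
The differential $d(\ff|_C)_z$ is injective outside finitely many points of $C$. If $\dot\ff$ vanishes at two points of $C$ outside this set, then $\gamma=0$ and $\dot\ff|_C=0$.

Now $H\cup H'$ meets the general fiber in two such points, and so does $H$ alone if $H\cdot C\geq2$. Therefore the differential of $(\rho_H,\rho_{H'})$, respectively of $\rho_H$, is injective at $\ff$.

(ii) The divisor $H$ dominates $Z$. Set $\KK=\CC(H)$, and let $\Gamma\subset\PP^n_\KK$ be the closure of the generic fiber of $\pi'$, with scalars extended to $\KK$. After trivializing $L$ at the generic point of $H$, the elements of $\rho_H(W)$ are $\KK$-points of the affine cone over $\Gamma$. For general complex coordinates $y_0,\ldots,y_n$ on the target, the projection of this cone to the $(y_0,y_1)$-plane is finite. So the projection $\rho_H(W)\to S^2$ has finite fibers.
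\end{proof}

\begin{lem}\label{lem:gap}
Let $c=(2n)^{1-n}$ and let $d$ be large with respect to $n$. If $W\subset\Bc_d$ is a fibered family with $\dim W>(4-c)\nu(d)$, then the general fibers of $\pi$ are the lines through a point $o$, and the general member of $W$ has multiplicity $d-1$ at $o$.
\end{lem}

\begin{proof}
Here $H$ is a general hyperplane. We write $S=H^0(H,dA)$ and $\nu=\nu(d)=\dim S$.

\smallskip

\textbf{\underline{Case 1:}} $A\cdot C\geq2$. Lemma \ref{lem:restrict} gives $\dim W\leq2\nu$, so this case does not occur.

\smallskip

\textbf{\underline{Case 2:}} $b\geq2$. We prove that $\dim\rho_H(W)\leq\nu+1$. This gives $\dim W\leq2\nu+2$, so this case does not occur either.

Choose general coordinates on the target. The projection to $(y_0,y_1,y_2)$ is finite on the cone over $\Gamma$, and it maps $\Gamma$ onto a geometrically irreducible plane curve $g=0$ of degree $b$ over $\KK$. The image $\mathcal P\subset S^3$ of $\rho_H(W)$ has the same dimension as $\rho_H(W)$. Let $P=(f_0,f_1,f_2)|_H$ be a general point of $\mathcal P$, with tangent space $T\subset S^3$. The entries of $P$ have no common factor.

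The singular points and the flexes of the projected fibers of $\pi'$, together with the ramification points of $y_1/y_0$ on them, come from a proper closed subset of $\PP^n$. As $H$ is general, $\phi(H)$ is not contained in it. So the $\KK$-point $P$ of the curve $g=0$ is none of these special points.

Differentiate the identity $g=0$ twice along a local parameterization of $\mathcal P$. For all $v,v'\in T$ we obtain
\begin{equation}\label{eq:hess}
\nabla g(P)\cdot v=0,\qquad \Hess g(P)(v,v')\in\nabla g(P)\cdot S^3.
\end{equation}
On the plane $\nabla g(P)^\perp\subset\KK^3$, the Hessian is a nonzero symmetric form with kernel $\KK P$. The linear form $u(v)=P_0v_1-P_1v_0$ has the same kernel on this plane. Therefore $\Hess g(P)(v,v')=h\,u(v)u(v')$ for some $h\in\KK^*$.

Since $T\cap\KK P\subset\CC P$, the space of forms $U=u(T)$ has dimension at least $\dim T-1$. By looking at leading monomials, we see that the products of two elements of $U$ span a space of dimension at least $2\dim U-1$. By \eqref{eq:hess}, $h$ times this space lies in $\nabla g(P)\cdot S^3$, which has dimension at most $3\nu-\dim T$. Thus $2\dim T-3\leq3\nu-\dim T$, that is, $\dim T\leq\nu+1$.

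\smallskip

\textbf{\underline{Case 3:}} $A\cdot C=b=1$. Then $\tilde G\cdot C=d-1$. Moreover $K_{\tilde V}\cdot C=-2$, so $K_{\tilde V/\PP^n}\cdot C=n-1$. Hence there is an exceptional prime divisor $E$ with $E\cdot C>0$ whose coefficient in $\tilde G$ is at least $k_E(d-1)/(n-1)$. By (d), every component of every member of $W$ has multiplicity at least
$$s=\left\lceil\frac{d-1}{2n-2}\right\rceil$$
along the center of $E$.

Suppose that this center has positive dimension. Then it meets $H$, and the entries of $\rho_H(W)$ all have multiplicity at least $s$ at a fixed point of $H$. Lemma \ref{lem:restrict} gives $\dim W\leq4(\nu(d)-\nu(s-1))$. This is less than $(4-c)\nu(d)$ for large $d$, a contradiction.

So the center is a point $o$. Since $E\cdot C>0$, the general fiber of $\pi$ is a line through $o$. A general line through $o$ meets the base locus of $\ff$ nowhere else, hence $1=b=d-\mult_o(\ff)$.
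\end{proof}

\subsection{Monoidal maps}

Assume that $n\geq3$, and let $\ff\in\Bc_d$ have multiplicity $d-1$ at a point $o$. In coordinates where $o=(0:\cdots:0:1)$, we can write $\ff=x_n\uu+\vv$, where $\uu$ and $\vv$ are tuples of forms of degrees $d-1$ and $d$ in $x_0,\ldots,x_{n-1}$. Dividing the $2$-minors of $(\uu,\vv)$ by their greatest common divisor, we get forms $\psi_{ij}$ of some degree $\delta\geq1$. They define the generically injective map
$$\psi:\PP^{n-1}\dto\mathbb G(1,n)$$
that sends a line through $o$ to its image under $\phi$.

Let $\Mc_\delta\subset\Bc_d$ be the constructible set of tuples that have such a point $o$ with the given value of $\delta$. We set
$$\sigma(\delta)=\nu(d)+\nu(d-1)+\nu(d-\delta)+\nu(d-1-\delta).$$
By a \emph{de Jonqui\`eres map} of degree $d$ we mean a birational map that is given, after linear changes of coordinates in the source and in the target, by
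\begin{equation}\label{eq:jonq}
(Qx_0:\cdots:Qx_{n-1}:P),
\end{equation}
where $P$ and $Q$ are coprime forms of degrees $d$ and $d-1$, both of degree at most one in $x_n$. These maps are among the stellar maps of \cite{Pan} (see also \cite{PS}). We include their parameter count for completeness.

\begin{lem}\label{lem:monoidal}
Assume that $n\geq3$ and $d\geq3$.
\begin{itemize}
\item[(i)] The tuples with given $o$ and $\psi$ form a set of dimension at most $\sigma(\delta)$.
\item[(ii)] $\Mc_1$ is the set of tuples that define de Jonqui\`eres maps. It is irreducible of dimension $\sigma(1)+n^2+2n-1$.
\item[(iii)] There is $\eta=\eta(n)>0$ such that $\dim\Mc_\delta<\sigma(1)$ whenever $2\leq\delta\leq\eta d$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Let $\Lambda_k$ be the space of tuples $\ww$ of forms of degree $k$ in $x_0,\ldots,x_{n-1}$ such that $\ww\wedge\psi=0$. Then $\uu\in\Lambda_{d-1}$ and $\vv\in\Lambda_d$, so it suffices to prove that $\dim\Lambda_k\leq\nu(k)+\nu(k-\delta)$.

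Choose general coordinates on the target. The points $x$ such that the line $\psi(x)$ lies in the hyperplane $y_0=0$ form a set of codimension at least two. Hence $\psi_{01},\ldots,\psi_{0n}$ have no common factor. If $\ww\in\Lambda_k$ and $w_0=0$, then $\ww$ is proportional to $(0,\psi_{01},\ldots,\psi_{0n})$, and the factor is a form of degree $k-\delta$. Thus the map $\ww\mapsto w_0$ has a kernel of dimension at most $\nu(k-\delta)$.

(ii) If $\delta=1$, the image of $\psi$ is a linear space of dimension $n-1$ in the Grassmannian. It therefore consists of lines through a point or of lines in a plane. The second possibility is excluded because $\phi$ is dominant and $n\geq3$. So $\psi$ is a projective isomorphism onto the set of lines through a point $o'$, and $\phi$ has the form \eqref{eq:jonq}. The converse is clear.

The points $o,o'$ depend on $2n$ parameters and the isomorphism on $n^2-1$. The pair $(P,Q)$ then ranges over a nonempty open subset of a vector space of dimension $\sigma(1)$. By Bertini's theorem, $o$ is the only singular point of a general $P$. So a general tuple of this kind determines all these data.

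(iii) By (i), we have $\dim\Mc_\delta\leq n+\binom{n+1}{2}\nu(\delta)+\sigma(\delta)$. For $2\leq\delta\leq\eta d$ and $\eta\leq1/2$,
$$\sigma(1)-\sigma(\delta)\geq\nu(d-1)-\nu(d-\delta)\geq\frac{\delta}{2}\cdot\frac{(d/2)^{n-2}}{(n-2)!},$$
whereas $n+\binom{n+1}{2}\nu(\delta)=O(\delta^{n-1})=O(\eta^{n-2}\delta d^{n-2})$. As $n\geq3$, it suffices to take $\eta$ small.
\end{proof}

\subsection{The component of maximal dimension}

We can now prove the result announced in the introduction.

\begin{thm}\label{thm:main}
For every $n\geq3$ there is an integer $d_0(n)$ such that, for all $d\geq d_0(n)$,
$$
\dim \Bir_d(\PP^n)=\binom{d+n-1}{n-1}+2\binom{d+n-2}{n-1}+\binom{d+n-3}{n-1}+n^2+2n-2.
$$
Moreover, the closure of the set of de Jonqui\`eres maps is the only irreducible component of $\Bir_d(\PP^n)$ of this dimension.
\end{thm}

\begin{proof}
By Lemma \ref{lem:monoidal}(ii), the right-hand side is $\dim\Mc_1-1$. So it suffices to prove that, for large $d$, every family $W\subset\Bc_d$ with $\dim W\geq\dim\Mc_1$ is contained in the closure of $\Mc_1$.

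Suppose that $W$ is not. By Lemma \ref{lem:monoidal}(iii), it is not contained in the closure of any $\Mc_\delta$ with $1\leq\delta\leq\eta d$. Replacing $W$ by a dense open subset, we may assume that it meets none of these sets.

Since $\sigma(1)=4\nu(d)-O(d^{n-2})$, Theorem \ref{thm:structure} provides a fibered family $W''\subset W$ with
\begin{equation}\label{eq:large}
\dim W''\geq4\nu(d)-O(d^{n-1-\varepsilon}).
\end{equation}
By Lemma \ref{lem:gap}, the fibers of $\pi$ are the lines through a point $o$, and the general members of $W''$ have multiplicity $d-1$ at $o$. They all have the same map $\psi$, because $\psi$ sends the fiber of $\pi$ over a point of $Z$ to the fiber of $\pi'$ over that point. By our choice of $W$, the degree of $\psi$ satisfies $\delta>\eta d$. Lemma \ref{lem:monoidal}(i) now gives
$$\dim W''\leq\sigma(\delta)\leq2\nu(d)+2\nu(\lfloor(1-\eta)d\rfloor).$$
This contradicts \eqref{eq:large} for large $d$.
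\end{proof}

\begin{rem}\rm
For $n=2$ the formula reads $4d+6$, and the statement holds for all $d\geq 2$ \cite{Ng,BCM}. In higher dimension, some lower bound on $d$ is necessary. For $n=3$ and $d=2$ the formula gives $26$, whereas $\Bir_2(\PP^3)$ has components of dimensions $26$, $28$ and $29$ \cite{PRV}.
\end{rem}

\subsection{Polynomial automorphisms}

Theorem \ref{thm:structure} applies to arbitrary families, and not only to components of $\Bc_d$. As an illustration, let $\Aut(\AA^n)_{\leq d}$ be the variety of polynomial automorphisms of degree at most $d$. For $n=2$ and $d\geq 2$, it has dimension $d+6$ \cite{FM}.

\begin{cor}
For every $n\geq2$, we have
$$\dim\Aut(\AA^n)_{\leq d}=\binom{d+n-1}{n-1}+O(d^{n-1-\varepsilon}).$$
\end{cor}

\begin{proof}
The maps $(x_1,\ldots,x_{n-1},x_n+P(x_1,\ldots,x_{n-1}))$ give the lower bound. For the upper bound, we may consider automorphisms of degree exactly $d$, which we view in $\Bc_d$ by homogenization. By Theorem \ref{thm:structure}, it suffices to prove that a fibered family $W$ of automorphisms has dimension at most $\nu(d)+1$.

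Let $\phi\in W$ be general. A tangent vector $\dot\phi$ is a tuple of polynomials of degree at most $d$, and $\xi=(d\phi)^{-1}\dot\phi$ is tangent to the fibers of $\pi$. As all Jacobian determinants are constant, the divergence of $\xi$ is the variation of $\log\det d\phi$, and it is a constant. So the divergence vanishes on a subspace $T_0\subset T_\phi W$ of codimension at most one.

If $T_0\neq 0$, fix $\dot\phi_0\in T_0$ with a nonzero component, say the first. For any $\dot\phi\in T_0$ we have $\xi=g\xi_0$ for a rational function $g$, and $\xi_0(g)=0$ because both divergences vanish. Hence $g\in\CC(Z)$ and $\dot\phi=g\dot\phi_0$. A general hyperplane $H$ dominates $Z$. If the first component of $\dot\phi$ vanishes on $H$, then $g$ vanishes on $H$, and so $g=0$. Thus $\dim T_0\leq\nu(d)$.
\end{proof}

\section{Modeling: tensor-product maps of large degree}\label{sec:modeling}

In this section, $V=(\PP^1)^n$ and $L$ has multidegree ${\bf a}=(a_1,\ldots,a_n)$ with all $a_i\geq1$. In geometric modeling, a map $V\dto\PP^n$ is written in the tensor-product Bernstein basis $(B_{\bf i})$ as
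$$\ff=\sum_{\bf i}w_{\bf i}\,(1,P_{\bf i})\,B_{\bf i},$$
where the $P_{\bf i}\in\AA^n$ are the control points and the $w_{\bf i}\neq0$ are the weights. The control net has $p=\prod(a_i+1)$ points, of which $p^\circ=\prod(a_i-1)$ are interior.

\subsection{Control points and weights}

For plane maps of bidegree $(1,1)$ and $(1,2)$, it is explained in \cite{BBC} how birationality can be restored by changing the weights and leaving the control points in place; see \cite{SGW} for bidegree $(1,k)$. Theorem \ref{thm:boundary} shows that this strategy has limits.

\begin{cor}
With the above notation:
\begin{itemize}
\item[(i)] $\dim\Bir(V,{\bf a})\leq(n+1)(p-p^\circ)-1$, which is the number of parameters carried by the boundary control points and their weights;
\item[(ii)] if $(n+1)p^\circ\geq2p$, then for a general control net no choice of weights gives a birational map, even if common factors are allowed.
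\end{itemize}
\end{cor}

\begin{proof}
We have $h^0(L)=p$ and $h^0(L+K_V)=p^\circ$, so (i) is Theorem \ref{thm:boundary}.

A tuple of multidegree ${\bf a}$ that defines a birational map is a product $h\gg$, where $\gg\in\Bc(V,{\bf a}')$ with $1\leq a_i'\leq a_i$, and $h$ lies in a space of dimension at most $p$. The quantity $p-p^\circ$ is increasing in each $a_i$. By (i), these tuples form a set of dimension at most $p+(n+1)(p-p^\circ)-1$, which is less than $np$. A tuple determines its control net, and the nets depend on $np$ parameters. This proves (ii).
\end{proof}

The hypothesis of (ii) holds as soon as all the $a_i$ are large with respect to $n$. It suffices that $a_i\geq10$ for $n=2$, and that $a_i\geq9$ for $n=3$.

\subsection{Maps of multidegree $(d,\ldots,d)$}

When all the degrees are equal, we can determine the leading term of the number of parameters.

\begin{thm}
For every $n\geq2$, we have
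$$\dim\Bir\left((\PP^1)^n,(d,\ldots,d)\right)=4d^{n-1}+O(d^{n-1-\varepsilon}).$$
\end{thm}

\begin{proof}
By Lemma \ref{lem:restrict}, a fibered family has dimension at most $4(d+1)^{n-1}$. The upper bound follows from Theorem \ref{thm:structure}, applied with $A$ of multidegree $(1,\ldots,1)$.

For the lower bound, let $d\geq2$. Use affine coordinates $x_1,\ldots,x_n$ and set $t=x_1x_2$. Take general polynomials $P_0,P_1,Q_0,Q_1$ in $t,x_3,\ldots,x_n$, where $P_0$ has degree $d$ in each variable and the other three have degree $d-2$ in each variable. Set $P=P_0+x_1P_1$ and $Q=Q_0+x_1Q_1$, and consider
$$\ff=(Q,\,Qt,\,Qx_3,\ldots,Qx_n,\,P).$$
Each entry has degree at most $d$ in each $x_i$, with equality for $P$, and $P$ and $Q$ are coprime. So $\ff$ has multidegree $(d,\ldots,d)$ and no common factor. The map is birational: it recovers $t,x_3,\ldots,x_n$, and $P/Q$ is a M\"obius function of $x_1$ over the field that they generate. These tuples depend on at least $4(d-1)^{n-1}$ parameters.
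\end{proof}

\end{document}
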